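\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\opm}{\Omega^\pm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\allowdisplaybreaks
\numberwithin{equation}{section}

\keywords{Monge--Amp\`ere equation, transmission problems, optimal transport, regularity.}
\subjclass[2020]{Primary: 35J96, 35B65. Secondary: 49Q22.}

\begin{document}

\title[Monge--Amp\`ere equations with jumping densities]{Optimal regularity for Monge--Amp\`ere equations with densities jumping across an interface}
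\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove optimal $C^{1,1}$ and piecewise $C^{2,\gamma}$ regularity for the Monge--Amp\`ere equation when the right-hand side has a jump of arbitrary size across a hypersurface.
In the plane, this holds for every $C^{1,1}$ interface.
In all dimensions, it holds for $C^{1,\alpha}$ interfaces whose denser side is convex, and in particular for hyperplanes.
Across any Lipschitz interface, the gradient is H\"older continuous with exponent $1/n$, however large the jump.
The proofs combine a comparison between curved and flat interfaces with a three-point maximum principle and a monotonicity formula.
Counterexamples show that the class $C^{1,1}$ and the exponent $1/n$ are sharp, and that the convexity assumption cannot be dropped.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, with $n\geq2$, be a convex domain, divided by a hypersurface $\Gamma$ into two open sets $\Omega^+$ and $\Omega^-$.
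We study strictly convex Alexandrov solutions of
\begin{equation}\label{eq:main}
\det D^2u=f:=f^+\chi_{\Omega^+}+f^-\chi_{\Omega^-}\qquad\hbox{in}~\Omega.
\end{equation}
Throughout, $\Omega^+$ and $\Omega^-$ are locally the two sides of a Lipschitz graph, $f^\pm$ is continuous on $\opm\cup\Gamma$, and $0<\lambda\leq f^\pm\leq\Lambda$.
No relation between $f^+$ and $f^-$ on $\Gamma$ is imposed.
Equation~\eqref{eq:main} governs the optimal transport of a body made of two materials of different densities onto a uniform one.
Strict convexity is automatic if $n=2$, and without it solutions in higher dimensions can be singular even for smooth $f$.

The interior theory of the Monge--Amp\`ere equation is well developed both for continuous and for merely bounded densities; see the books~\cite{F,Le}.
Caffarelli~\cite{C3} proved $W^{2,p}$ estimates for continuous $f$ and $C^{2,\gamma}$ estimates for H\"older $f$, and solutions are $C^2$ when $f$ is Dini continuous~\cite{JW}.
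If one only knows that $\lambda\leq f\leq\Lambda$, then $u\in C^{1,\beta}$ by~\cite{C4} and $u\in W^{2,1+\vep}$ by~\cite{DFS,Sch}.
The examples of Wang~\cite{W} show that $\beta$ and $\vep$ tend to zero as $\Lambda/\lambda\to\infty$.
A density with a jump falls in the second class, where the estimates take no account of the shape of the discontinuity.

Equation~\eqref{eq:main} is a transmission problem.
Indeed, suppose that $f^\pm$ are constants, and let $\nu$ be the unit normal pointing into $\Omega^+$.
Formally, each derivative $u_e=\partial_eu$ satisfies
\begin{equation}\label{eq:linearized}
\operatorname{div}\big(\cof(D^2u)\nabla u_e\big)=(f^+-f^-)(\nu\cdot e)\,H^{n-1}|_\Gamma.
\end{equation}
For the Laplacian, solutions of equations with such surface measures are Lipschitz.
This was shown by Caffarelli, Soria-Carro, and Stinga~\cite{CSCS} for $C^{1,\alpha}$ interfaces.
It remains true for $C^{1,\rm Dini}$ interfaces by the work of Dong~\cite{D} and of Erneta and Soria-Carro~\cite{ES}.
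Piecewise estimates are also available for composite media~\cite{LV} and for uniformly elliptic fully nonlinear transmission problems~\cite{Er,SS}.
It is thus natural to ask whether $\nabla u$ is Lipschitz.
The results just quoted do not apply, because the uniform ellipticity of~\eqref{eq:linearized} is exactly what has to be proved.
When $\Gamma$ is a line in the plane and $f^\pm$ are constants, a partial Legendre transform makes the equation linear.
Beyond this case the question was open, as far as we know, even for a hyperplane in $\R^3$.
The closest results concern optimal maps at the boundary of convex domains, where the density vanishes on one side; see Chen, Liu, and Wang~\cite{CLW}, Jhaveri and Savin~\cite{JS}, and especially Collins and Tong~\cite{CT}.

The answer differs from the linear one.
In the plane, the regularity of $\Gamma$ needed to allow arbitrary jumps is $C^{1,1}$, and no class $C^{1,\alpha}$ with $\alpha<1$ suffices.
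Below, a function is \emph{Dini continuous} if it locally has a nondecreasing modulus of continuity $\omega$ with $\int_0^1\omega(r)\,\frac{dr}r<\infty$.

\begin{thm}[Optimal regularity in the plane]\label{thm:plane}
Let $n=2$, let $\Gamma$ be of class $C^{1,1}$, and let $f^\pm$ be Dini continuous on $\opm\cup\Gamma$.
Then every solution of~\eqref{eq:main} belongs to $C^{1,1}_{\rm loc}(\Omega)$.
If $f^\pm\in C^{0,\gamma}$ for some $\gamma\in(0,1)$, then $u\in C^{2,\gamma}_{\rm loc}(\opm\cup\Gamma)$.
\end{thm}

Clearly, $u$ is not $C^2$ near a point of $\Gamma$ where $f^+\neq f^-$.
Less regularity of $\Gamma$ is needed if it bends in the right direction, and then the dimension plays no role.

\begin{thm}[Flat and convex interfaces]\label{thm:convex}
Let $n\geq2$, let $\Gamma$ be of class $C^{1,\alpha}$ with $\alpha\in(0,1)$, and let $f^\pm$ be Dini continuous on $\opm\cup\Gamma$.
Assume that each $x_0\in\Gamma$ is the center of a ball $B$ such that, up to exchanging the two phases,
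\[
\Omega^+\cap B\hbox{ is convex}\qquad\hbox{and}\qquad f^+(x_0)\geq f^-(x_0).
\]
This holds, for instance, if $\Gamma$ is part of a hyperplane.
Then every solution of~\eqref{eq:main} belongs to $C^{1,1}_{\rm loc}(\Omega)$.
If $f^\pm\in C^{0,\alpha}$, then $u\in C^{2,\alpha}_{\rm loc}(\opm\cup\Gamma)$.
\end{thm}

For a general interface, the H\"older exponent of the gradient does not degenerate with the jump.

\begin{thm}[A universal H\"older exponent]\label{thm:holder}
Let $n\geq2$ and let $\Gamma$ be Lipschitz.
Then every solution of~\eqref{eq:main} belongs to $C^{1,\sigma}_{\rm loc}(\Omega)$, for some $\sigma>1/n$ depending only on $n$ and $\Lambda/\lambda$.
\end{thm}

One family of examples shows that the three theorems are sharp.
For every $n\geq2$ and every $\alpha<1$ close to $1$, Theorem~\ref{thm:counter} gives a solution with constant $f^\pm$ and $\Gamma=\{x_n=|x'|^{1+\alpha}\}$ that is not $C^{1,1}$.
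The H\"older exponent of its gradient tends to $1/n$ as $\alpha\to1$.

Theorems~\ref{thm:plane} and~\ref{thm:convex} rest on a pointwise expansion.
Let $\cP$ be the space of $C^1$ functions on $\R^n$ that agree with a polynomial of degree at most two on each half-space $\{\pm x_n>0\}$.
Let $\cP_M$ consist of those $P\in\cP$ with $M^{-1}I\leq D^2P\leq MI$.

\begin{thm}[Pointwise estimates on $\Gamma$]\label{thm:pointwise}
Given $M\geq1$ and $\mu\in(0,1)$, there are $\vep_0,C>0$, depending only on $n$, $M$, and $\mu$, with the following property.
Let $u$ solve~\eqref{eq:main} in $B_1$, and let $P\in\cP_M$ satisfy $\det D^2P=f_0^\pm$ in $\{\pm x_n>0\}$.
Suppose that, for a nondecreasing function $\omega$ and all $r\leq1$,
\begin{equation}\label{eq:flatness}
B_r\cap\{\pm x_n>r\omega(r)\}\subset\opm,\qquad |f^\pm-f_0^\pm|\leq\omega(r)\quad\hbox{in}~\opm\cap B_r,
\end{equation}
and that
\[
\|u-P\|_{L^\infty(B_1)}+\omega(1)+\int_0^1\frac{\omega(t)}{t}\,dt\leq\vep_0.
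\]
Then there is $P_*\in\cP_{2M}$ with $\det D^2P_*=\det D^2P$ such that, for all $r\leq1$,
\[
\sup_{B_r}|u-P_*|\leq Cr^2\varpi(r),\qquad\varpi(r):=\vep_0r^\mu+\int_0^1\min\Big\{1,\frac{r^\mu}{t^\mu}\Big\}\frac{\omega(t)}{t}\,dt.
\]
\end{thm}

Observe that $\varpi(r)\to0$ as $r\to0$, and that $\varpi(r)=O(r^\gamma)$ if $\omega(r)=O(r^\gamma)$ with $\gamma<\mu$.

\begin{cor}[Optimal transport]\label{cor:ot}
Let $X,Y\subset\R^n$ be bounded domains, with $Y$ convex, and let $\alpha\in(0,1)$.
Let $\rho_0$ and $\rho_1$ be probability densities on $X$ and $Y$, bounded away from zero and infinity.
Assume that $\rho_1\in C^{0,\alpha}(\overline Y)$, and that $\rho_0$ is $C^{0,\alpha}$ on each side of an interface $\Gamma\subset X$ as in Theorem~\ref{thm:plane} or Theorem~\ref{thm:convex}.
Then the optimal map from $\rho_0$ to $\rho_1$ for the quadratic cost is locally bi-Lipschitz in $X$, and is $C^{1,\alpha}$ up to $\Gamma$ from each side.
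\end{cor}

To prove Theorem~\ref{thm:pointwise} we follow the scheme of Erneta and Soria-Carro~\cite{ES}, which builds on Caffarelli's approximation method~\cite{C1}.
At each scale, the curved problem is compared with a flat one having the same boundary values.
The error is linear in the distance between the two interfaces, so it can be summed under a Dini condition.
In~\cite{ES} the error is computed with the Green's function.
Here we obtain it by sliding the solution in the normal direction (Lemma~\ref{keylemma}), and we treat the flat problem by linearization, in the spirit of Savin~\cite{S2}.

The new difficulty is to reach the perturbative regime.
Solutions must be rescaled by affine maps that normalize their sections, and these maps can magnify the curvature of $\Gamma$.
In a section of diameter $d$ and inradius $w$, a $C^{1,\alpha}$ interface is only known to be flat up to an error $d^{1+\alpha}/w$.
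We control this ratio in two ways.
The first is a three-point maximum principle for densities that are monotone in one direction (Proposition~\ref{prop:three}).
We believe this estimate to be new, although the quantity involved resembles the determinants of Karlin and McGregor~\cite{KM} and the concavity function of Korevaar~\cite{K}.
The second is the monotonicity formula discovered by Collins and Tong~\cite{CT} for optimal maps between convex domains.
Their computation has a favorable sign when the denser phase is convex (Proposition~\ref{prop:mono}).

One case is not settled here.
For $n\geq3$, we do not know whether solutions are $C^{1,1}$ across a $C^{1,1}$ interface when the jump is large and the denser phase is not convex.
\medskip

Section~\ref{sec:prelim} collects the known results that we use.
The singular solutions are constructed in Section~\ref{sec:counter}.
Section~\ref{sec:key} compares the curved and flat problems, and Section~\ref{sec:shape} studies the shape of the sections.
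The theorems above are proved in Section~\ref{sec:proofs}, with a routine patching argument deferred to Appendix~\ref{sec:patch}.

\section{Preliminaries}\label{sec:prelim}

We write $x=(x',x_n)$ and $B_r=B_r(0)$.
The inverse of $D^2v$ is $(v^{ij})$, and repeated indices are summed.
A constant is \emph{universal} if it depends only on $n$, $\lambda$, and $\Lambda$.

\begin{defn}
A convex function $u$ satisfies $\det D^2u=f$ in the Alexandrov sense if $|\partial u(E)|=\int_Ef$ for all Borel sets $E$.
A \emph{solution} of~\eqref{eq:main} is a strictly convex function with this property.
If $\ell_x$ is a supporting affine function of $u$ at $x$, the set $S_h(x)=\{u<\ell_x+h\}$ is a \emph{section} of $u$.
We write $S_h=S_h(0)$.
\end{defn}

We freely use the comparison principle, the stability of Alexandrov solutions, and the solvability of the Dirichlet problem, either in a ball with continuous data or in a bounded convex domain with affine data~\cite[Chapter~2]{F}.
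The next statement summarizes Caffarelli's theory~\cite{C2,C3,C4}; see also~\cite[Chapter~4]{F}.

\begin{thm}\label{thm:caff}
Let $u$ be convex, with $\lambda\leq\det D^2u\leq\Lambda$ in $\Omega$.
There are universal constants $c_0,\beta\in(0,1)$ such that the following holds.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The function $u$ is strictly convex in every section compactly contained in $\Omega$, and everywhere if $\Omega=\R^n$.
Where $u$ is strictly convex it is locally $C^{1,\beta}$, and it is smooth if $\det D^2u$ is.
\item Let $u$ be strictly convex, and let $x$ range in a compact set $F\subset\Omega$.
Then $\operatorname{diam}S_h(x)\to0$ uniformly as $h\to0$.
For small $h$, and for all $h$ if $\Omega=\R^n$, there is a matrix $A=A_{x,h}$ with
\begin{equation}\label{eq:john}
\det A=h^{n/2},\qquad AB_{c_0}\subset S_h(x)-x\subset AB_{1/c_0}.
\end{equation}
\item Let $\cE$ be the class of convex functions $v\geq0$ on $\R^n$ with $v(0)=0$, $\lambda\leq\det D^2v\leq\Lambda$, $v\leq1$ in $B_{c_0}$, and $v\geq1$ outside $B_{1/c_0}$.
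With constants uniform in $v\in\cE$,
\begin{equation}\label{eq:class}
v(x)\geq c|x|^{1+\beta}\quad\hbox{for}~|x|\geq1,\qquad\|v\|_{C^{1,\beta}(B_R)}\leq C(R).
\end{equation}
\item In the setting of \emph{(ii)}, let $x_j\in F$, $h_j\to0$, and $A_j=A_{x_j,h_j}$.
A subsequence of the functions $h_j^{-1}(u-\ell_{x_j})(x_j+A_j\,\cdot\,)$ converges in $C^1_{\rm loc}(\R^n)$ to some $v\in\cE$.
\end{enumerate}
\end{thm}

We call the limit in (iv) a \emph{blow-up of $u$ along $F$}, or \emph{at $x_0$} if $F=\{x_0\}$.
When $\det D^2u=f$, the density $\det D^2v$ is the weak-$*$ limit of $f(x_j+A_j\,\cdot\,)$.
Composing $A$ on the right with a rotation preserves~\eqref{eq:john}, so we always arrange that $A^Te_n$ is a positive multiple of $e_n$.
Then $A$ preserves both half-spaces $\{\pm x_n>0\}$.

\begin{rem}[Approximation]\label{rem:approx}
Let $v\in\cE$ with $\det D^2v=g$, and let $g_j\to g$ almost everywhere, where $g_j$ is smooth and $\lambda\leq g_j\leq\Lambda$.
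Fix $R>0$.
Solving the Dirichlet problem in a large section of $v$ and subtracting the tangent plane at $0$, we get smooth convex functions $v_j\geq0$ with $v_j(0)=0$, $\det D^2v_j=g_j$, and $v_j\to v$ in $C^1(B_R)$.
For large $j$ they satisfy~\eqref{eq:class} in $B_R$, after a universal change of the constants.
\end{rem}

We need the weak Harnack inequality of Caffarelli and Guti\'errez~\cite{CG}; see also~\cite{Le}.

\begin{thm}\label{thm:CG}
There are universal $C,\beta_0>0$ with the following property.
Let $v$ be smooth and convex with $\lambda\leq\det D^2v\leq\Lambda$, and let $S_{Ch}(x)$ be compactly contained in its domain.
If $W\geq0$ is smooth and $v^{ij}W_{ij}\leq0$ in $S_{Ch}(x)$, then
\[
|\{W>t\}\cap S_h(x)|\leq C\Big(t^{-1}\inf_{S_h(x)}W\Big)^{\beta_0}|S_h(x)|\qquad\hbox{for all}~t>0.
\]
\end{thm}

The proof of Pogorelov's estimate differentiates the equation in one direction only, and gives the following statement; see~\cite{S3}.

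\begin{thm}\label{thm:pog}
Let $v$ be smooth and convex on the closure of a bounded convex domain $D$, with $v=0$ on $\partial D$.
If $\det D^2v$ is positive and constant along a unit vector $e$, then $|v|\,v_{ee}\leq C(n,\sup_D|v_e|)$ in $D$.
\end{thm}

Growth estimates pass from the blow-ups to the solution with a small loss in the exponent.

\begin{lem}\label{lem:growth}
Let $u$ solve~\eqref{eq:main}, let $F\subset\Omega$ be compact, $|e|=1$, and $0<\sigma<\sigma'$.
Suppose that there is $K$ such that, whenever $v$ is a blow-up along $F$ and $A_j^{-1}e/|A_j^{-1}e|\to e'$, we have $v(te')\leq K|t|^{1+\sigma'}$ for $|t|\leq1/K$.
Then there is $C$ such that
\[
(u-\ell_x)(x+te)\leq C|t|^{1+\sigma}\qquad\hbox{for}~x\in F~\hbox{and}~|t|\leq1/C.
\]
\end{lem}

\begin{proof}
It is enough to consider $t>0$.
Define $\rho(x,h)>0$ by $(u-\ell_x)(x+\rho(x,h)e)=h$.
For fixed $\tau\in(0,1)$, the ratio $\rho(x,\tau h)/\rho(x,h)$ is unchanged by the rescaling in Theorem~\ref{thm:caff}(iv).
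Along a blow-up sequence it converges to the same ratio for $v$, $e'$, and $h=1$, which is at least $c_0(\tau/K)^{1/(1+\sigma')}$ if $\tau$ is small.
Fix $\tau$ so that this number exceeds $\tau^{1/(1+\sigma)}$.
By compactness, there is $h_0>0$ such that
\[
\rho(x,\tau h)\geq\tau^{1/(1+\sigma)}\rho(x,h)\qquad\hbox{for}~x\in F~\hbox{and}~h\leq h_0.
\]
Iteration gives $\rho(x,h)\geq ch^{1/(1+\sigma)}$ for $h\leq h_0$, which is the claim.
\end{proof}

\section{Counterexamples to $C^{1,1}$ regularity}\label{sec:counter}

As in~\cite{W}, we look for solutions with an anisotropic homogeneity.
The point is that the density must take only two values, one on each side of a graph.
We perturb the function $(|x'|^2-x_n)_+^{1+1/n}$, whose density is a positive constant below the paraboloid and zero above it.
Up to a factor, this function solves the obstacle problem studied by Savin~\cite{S1}.

\begin{thm}[$\Gamma$ only $C^{1,\alpha}$]\label{thm:counter}
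Let $n\geq2$ and let $\alpha<1$ be sufficiently close to $1$.
Set $\opm=\{\pm(x_n-|x'|^{1+\alpha})>0\}$.
There are constants $f^\pm>0$ and $c_\pm>0$, and a solution $u$ of~\eqref{eq:main} in $\R^n$, such that
\[
u(\pm te_n)=c_\pm\,t^{\frac{2(n+\alpha)}{n(1+\alpha)}}\qquad\hbox{for}~t\geq0.
\]
The exponent is less than $2$, and it tends to $1+1/n$ as $\alpha\to1$.
\end{thm}

\begin{proof}
Put $a=\frac{n}{2(n+\alpha)}$ and $b=(1+\alpha)a$, so that $0<a<b<1$ and $(n-1)a+b=n/2$.
Writing $r=|x'|$ and $y=x_n$, we seek $u=u(r,y)$ with
\begin{equation}\label{eq:homog}
u(h^ar,h^by)=h\,u(r,y)\qquad\hbox{for all}~h>0.
\end{equation}
The density $\det D^2u$ is then constant along the orbits of these dilations.

\medskip\noindent\textbf{Step 1:} \textit{The equation of the level curve $\{u=1\}$.}
On the manifold
\[
\mathcal M=\{(r,y,p,q):r>0,\ p>0,\ arp+byq=1\},
\]
set $J=(r/p)^{n-2}$ and
\[
N=a(1-a)rp+b(1-b)yq=1-b+a(b-a)rp>0.
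\]
Consider the system
\begin{equation}\label{eq:ode}
\begin{aligned}
\dot r&=-q,&\qquad N\dot p&=-byJ-(1-a)(b-a)p^2q,\\
\dot y&=p,&N\dot q&=arJ-(1-b)(b-a)pq^2.
\end{aligned}
\end{equation}
Its solutions satisfy
\begin{equation}\label{eq:ode2}
ar\dot p+by\dot q=(a-b)pq,\qquad(1-a)p\dot q-(1-b)q\dot p=J.
\end{equation}
The first identity shows that~\eqref{eq:ode} is tangent to $\mathcal M$.
Along a trajectory, $y/r^{1+\alpha}$ has derivative $1/(ar^{2+\alpha})>0$.
Hence the curve $(r,y)$ meets each orbit at most once, and transversally.
Let $u_0$ be the smooth function satisfying~\eqref{eq:homog} that equals $1$ on this curve.

The vector $(p,q)$ is normal to the curve, and its scalar product with $Z=(ar,by)$ is $1$.
By Euler's identity, it is the gradient of $u_0$ on the curve.
There, the Hessian $H$ of $u_0$ in the variables $(r,y)$ satisfies
\[
HZ=\big((1-a)p,(1-b)q\big),\qquad H(-q,p)=(\dot p,\dot q).
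\]
Since $Z$ and $(-q,p)$ have determinant $1$, \eqref{eq:ode2} gives $\det H=J$.
Also $HZ\cdot Z=N>0$, so $H$ is positive definite.
The other $n-2$ eigenvalues of $D^2u_0$ equal $p/r$.
Therefore $D^2u_0>0$ and $\det D^2u_0=1$.

\medskip\noindent\textbf{Step 2:} \textit{A trajectory from the lower axis to $\{y>0,\,q>0\}$.}
On $\mathcal M\cap\{q<0\}$ we use the coordinates
\[
s=\log r,\qquad S=rp,\qquad T=(r/p)^{n-1}q^{-2},
\]
so that $q=-(r^2/S)^{(n-1)/2}T^{-1/2}$ and $byq=1-aS$.
Denote $d/ds$ by a prime, and let
\[
G=\frac{T-\alpha(1-b)}{1-b+a(b-a)S}.
\]
From~\eqref{eq:ode} we get $y'=S/|q|$ and $q'/q=-aSG$.
Thus~\eqref{eq:ode} is equivalent to the planar system
\begin{equation}\label{eq:planar}
\frac{S'}{S}=1+\alpha+(1-aS)G,\qquad\frac{T'}{T}=(n-1)(1-\alpha)+\big((n+1)aS-(n-1)\big)G.
\end{equation}
The point $(S,T)=(0,1-b)$, where $G=1-\alpha$, is a saddle with eigenvalues $2$ and $1-n$.
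We follow the branch of its unstable manifold that lies in $\{S>0\}$.
As $s\to-\infty$, the quotient $S/r^2$ has a positive limit.
Hence $p\to0$, while $q$ and $y$ have negative limits.

For $\alpha=1$ this branch is the whole half-line $\{S>0,\,T=1-b\}$.
By continuous dependence on $\alpha$, it enters $\{aS>1\}$ when $\alpha<1$ is close to $1$.
Fix such an $\alpha$.
We have $G>0$ along the branch, because $T'>0$ on $\{G=0\}$.
The branch cannot leave $\{aS>1\}$, because $S'>0$ on $\{aS=1\}$.
In that region $y>0$, and
\[
S'\leq2S,\qquad\frac{T'}{T}\geq(n-1)(1-\alpha)+2aSG\geq(n-1)(1-\alpha)+c\big(T-\alpha(1-b)\big).
\]
Therefore $T$ blows up at a finite time $s_*$, with $T\leq C/(s_*-s)$ near $s_*$.
Since $Se^{-2s}$ decreases and $aS>1$, the function $S$ has a finite positive limit.
It follows that $q\to0$ and that $y'\leq C\sqrt T$ is integrable up to $s_*$.
So the trajectory converges to a point of $\mathcal M$ with $y>0$ and $q=0$.
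It gets there in finite time for~\eqref{eq:ode}, since $\dot y=p$.
At that point $\dot q>0$, and we continue the trajectory to a point $(r_1,y_1,p_1,q_1)$ with $y_1,q_1>0$.

By Step~1, this defines $u_0$ on $\{y\leq\kappa r^{1+\alpha}\}\setminus\{0\}$, where $\kappa=y_1/r_1^{1+\alpha}>0$.
The limits as $s\to-\infty$ show that $u_0$ is $C^1$ across the negative $x_n$-axis.

\medskip\noindent\textbf{Step 3:} \textit{Gluing.}
Since $0<ar_1p_1<1$, the trajectory contains a point $(r_0,y_0,p_0,q_0)$ with $r_0p_0=r_1p_1$ and $y_0,q_0<0$.
Then also $y_0q_0=y_1q_1$.
Define $u(0)=0$ and
\[
u(r,y)=\begin{cases}
u_0(r,y)&\hbox{if}~y\leq\kappa r^{1+\alpha},\\
u_0\big(\frac{r_0}{r_1}r,\frac{y_0}{y_1}y\big)&\hbox{if}~y\geq\kappa r^{1+\alpha}.
\end{cases}
\]
Both expressions have value $1$ and gradient $(p_1,q_1)$ at $(r_1,y_1)$.
By~\eqref{eq:homog}, they agree to first order on the whole interface, and $u\in C^1(\R^n)$.
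Away from the $x_n$-axis, $u$ is locally $C^{1,1}$, with a positive definite Hessian on each side.
Hence $u$ is convex.
The gradient maps the axis into itself, so the axis carries no Monge--Amp\`ere mass.
Thus $u$ is an Alexandrov solution with density $1$ below the interface and $(r_0/r_1)^{2(n-1)}(y_0/y_1)^2$ above it.
It is strictly convex by Theorem~\ref{thm:caff}(i).
A dilation in $x_n$ makes $\kappa=1$, and~\eqref{eq:homog} gives $u(\pm te_n)=c_\pm t^{1/b}$.
\end{proof}

\begin{rem}
In these examples $\Omega^+$ is convex, so Theorem~\ref{thm:convex} forces $f^+<f^-$.
Exchanging the two densities, with the same interface, produces an equation all of whose solutions are $C^{1,1}_{\rm loc}$.
\end{rem}

\section{Comparison with the flat problem}\label{sec:key}

In this section we fix $P\in\cP_M$ and write $f_0=\det D^2P$.
This function equals a constant $f_0^\pm\in[M^{-n},M^n]$ in $\{\pm x_n>0\}$.
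Unless stated otherwise, constants depend only on $n$ and $M$.
The first lemma is the Monge--Amp\`ere counterpart of~\cite[Lemma~4.1]{ES}.

\begin{lem}\label{keylemma}
Let $u$ solve~\eqref{eq:main} in $B_1$, with $|u-P|\leq1$.
Assume that, for a sufficiently small $\delta\geq0$,
\[
B_1\cap\{\pm x_n>\delta\}\subset\opm,\qquad|f^\pm-f_0^\pm|\leq\delta\quad\hbox{in}~\opm\cap B_1.
\]
Let $v$ be the convex solution of $\det D^2v=f_0$ in $B_{3/4}$ with $v=u$ on $\partial B_{3/4}$.
Then
\[
\sup_{B_{3/4}}|u-v|\leq C\delta.
\]
\end{lem}

\begin{proof}
After subtracting an affine function, $|u|\leq C$ in $B_1$, and so $|\nabla u|\leq C$ in $B_{7/8}$.
By reflection we may assume that $f_0^+\leq f_0^-$.
Considering separately $x_n>0$ and $x_n<0$, we see that
\[
f(x+\delta e_n)\leq f_0(x)+\delta,\qquad f(x-\delta e_n)\geq f_0(x)-\delta\qquad\hbox{for a.e.}~x\in B_{3/4}.
\]
Hence the functions
\[
\overline u(x)=(1+M^n\delta)^{-1/n}u(x+\delta e_n),\qquad\underline u(x)=(1-M^n\delta)^{-1/n}u(x-\delta e_n)
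\]
satisfy $\det D^2\overline u\leq f_0\leq\det D^2\underline u$ in $B_{3/4}$.
Both differ from $u$ by at most $C\delta$ on $\overline{B_{3/4}}$.
The comparison principle gives $\underline u-C\delta\leq v\leq\overline u+C\delta$.
\end{proof}

The second lemma improves the approximation of a solution of the flat problem.

\begin{lem}\label{lem:improve}
Let $\mu\in(0,1)$.
There are $\rho,\vep_1\in(0,1/4)$, depending only on $n$, $M$, and $\mu$, with the following property.
If $v\in C(\overline{B_{3/4}})$ is convex, $\det D^2v=f_0$, and $|v-P|\leq\vep\leq\vep_1$, then there is $P'\in\cP$ with $\det D^2P'=f_0$ and
\[
\sup_{B_\rho}|v-P'|\leq\tfrac14\rho^{2+\mu}\vep,\qquad\sup_{B_1}|P'-P|\leq C\vep.
\]
\end{lem}

\begin{proof}
Every element of $\cP$ is a polynomial plus a multiple of $(x_n)_+^2$.
Thus only the entry $P_{nn}$ of $D^2P$ jumps, and $\det D^2P$ is an affine function of this entry.

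\medskip\noindent\textbf{Step 1:} \textit{Equicontinuity.}
We claim that $w=(v-P)/\vep$ satisfies
\begin{equation}\label{eq:equi}
|w(x)-w(y)|\leq C\big(|x-y|+\sqrt\vep\big)^{\beta_1}\qquad\hbox{for}~x,y\in\overline{B_{1/2}},
\end{equation}
for some $\beta_1>0$, provided $\vep$ is small.
Let $\tilde P$ be a mollification of $P$ in the variable $x_n$.
Then $\det D^2\tilde P$ is the mollification of $f_0$.
Let $\tilde v$ solve $\det D^2\tilde v=\det D^2\tilde P$ in $B_{3/4}$, with $\tilde v=v$ on the boundary.
As the mollification parameter tends to zero, $z=\tilde v-\tilde P$ converges uniformly to $v-P$.
So we may assume that $|z|\leq2\vep$, and estimate $z$ instead.

By convexity, each subgradient of $\tilde v$ at $x\in B_{2/3}$ is within $C\sqrt\vep$ of $\nabla\tilde P(x)$.
Hence, for $C\vep\leq h\leq c$, the sections $S_h(x)$ of both $\tilde v$ and $\tilde P$ lie between $B_{\sqrt h/C}(x)$ and $B_{C\sqrt h}(x)$.
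In particular, $\tilde v$ is smooth in $B_{2/3}$ by Theorem~\ref{thm:caff}(i).
The two Hessians have the same determinant, so the arithmetic-geometric mean inequality gives
\[
\tilde v^{ij}z_{ij}\leq0\leq\tilde P^{ij}z_{ij}.
\]
Let $L$ be a large constant, $x\in\overline{B_{1/2}}$, $C\sqrt\vep\leq r\leq c/L$, and $B=B_{Lr}(x)$.
One of the functions $z-\inf_Bz$ and $\sup_Bz-z$ is at least $\frac12\osc_Bz$ on half of $B_r(x)$.
We apply Theorem~\ref{thm:CG} to it, with $\tilde v$ in the first case and $\tilde P$ in the second, in a section of height $Cr^2$ containing $B_r(x)$.
It follows that this function is at least $c\osc_Bz$ in all of $B_r(x)$.
Therefore $\osc_{B_r(x)}z\leq(1-c)\osc_{B_{Lr}(x)}z$, and iteration gives~\eqref{eq:equi}.

\medskip\noindent\textbf{Step 2:} \textit{The linear problem.}
Let $\tilde w$, with $|\tilde w|\leq1$, be a weak solution of the uniformly elliptic equation
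\begin{equation}\label{eq:lin}
\operatorname{div}\big(\cof(D^2P)\nabla\tilde w\big)=0\qquad\hbox{in}~B_{1/2}.
\end{equation}
A linear change of variables preserving $x_n$ turns $D^2P$ into $\operatorname{diag}(1,\dots,1,m(x_n))$, where $m$ is a positive constant on each half-line.
The equation becomes $m(x_n)\Delta_{x'}\tilde w+\tilde w_{nn}=0$.
The derivatives of $\tilde w$ in $x'$ of every order solve the same equation.
They are locally bounded, by the Caccioppoli and De Giorgi estimates.
The equation then bounds their second derivatives in $x_n$, and hence their first derivatives in $x_n$.
Thus $\tilde w$ is locally $C^{1,1}$, it is $C^{2,1}$ up to $\{x_n=0\}$ from each side, and $P^{ij}\tilde w_{ij}=0$ for $x_n\neq0$.
Its two one-sided Taylor polynomials at $0$ form a function $Q\in\cP$ with
\begin{equation}\label{eq:taylor}
P^{ij}Q_{ij}=0,\qquad\sup_{B_1}|Q|\leq C_*,\qquad|\tilde w-Q|\leq C_*|x|^3\quad\hbox{in}~B_{1/4}.
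\end{equation}
We fix $\rho<1/4$ such that $C_*\rho^3\leq\frac18\rho^{2+\mu}$.

\medskip\noindent\textbf{Step 3:} \textit{Compactness.}
Suppose that the lemma fails, with this $\rho$ and $C=C_*+1$, along sequences $v_j$, $P_j$, and $\vep_j\to0$.
We subtract affine functions and pass to a subsequence, so that $P_j\to P$ in $\cP_M$.
By~\eqref{eq:equi}, we may also assume that $(v_j-P_j)/\vep_j\to w$ uniformly in $\overline{B_{1/2}}$, with $w$ continuous.
Let $\tilde w\in C(\overline{B_{1/2}})$ solve~\eqref{eq:lin} with $\tilde w=w$ on $\partial B_{1/2}$.

Fix $\tau>0$ and $r<1/2$.
For large $j$, the functions $P_j+\vep_j(\tilde w\pm\tau|x|^2)$ are convex and $C^{1,1}$ in $B_r$.
Their Hessian determinants are respectively larger and smaller than $\det D^2P_j$.
We compare them with $v_j$, and let $j\to\infty$, $\tau\to0$, and $r\to1/2$.
This gives $w=\tilde w$.

With $Q$ as in~\eqref{eq:taylor}, we have $\det D^2(P_j+\vep_jQ)=\det D^2P_j+o(\vep_j)$.
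Adding multiples of $(x_n)_+^2$ and $(x_n)_-^2$ of size $o(\vep_j)$, we obtain $P_j'\in\cP$ with $\det D^2P_j'=\det D^2P_j$.
By~\eqref{eq:taylor}, $P_j'$ has the required properties for large $j$, a contradiction.
\end{proof}

\section{The shape of the sections}\label{sec:shape}

A blow-up of a solution of~\eqref{eq:main} need not have a flat interface.
However, two properties of the density survive every affine rescaling: monotonicity in some direction, and convexity of the denser phase.
We take them in turn.
Unless stated otherwise, constants in this section are universal.

\begin{prop}[Three-point estimate]\label{prop:three}
There is $k\in(1,n)$, depending only on $n$ and $\Lambda/\lambda$, with the following property.
If $v\in\cE$ and $g=\det D^2v$ is monotone along a unit vector $e$, then
\[
v(te)\leq C|t|^{1+1/k}\qquad\hbox{for}~|t|\leq1/C.
\]
\end{prop}

\begin{proof}
We may assume that $e=e_n$ and $\partial_ng\leq0$.
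Mollifying $g$ and using Remark~\ref{rem:approx}, we may also assume that $v$ is smooth.
It is then only defined in a large ball, which contains all the points used below.
Set
\begin{equation}\label{eq:k}
c_1=\frac12\Big(\frac{\lambda}{n(n+1)\Lambda}\Big)^{\frac1{n-1}},\qquad\theta=1-\frac{c_1}2,\qquad k=1+(n-1)\theta.
\end{equation}

\medskip\noindent\textbf{Step 1:} \textit{Partial Legendre transform.}
Let $V(x',q)=\sup_y\big(qy-v(x',y)\big)$.
By~\eqref{eq:class}, there is a universal $L$ such that $V\leq-2$ when $|x'|=L$ and $|q|\leq1$.
For $|x'|\leq L$ and $|q|\leq2$, the supremum is attained at the point $y=V_q(x',q)$ where $v_n(x',y)=q$, and $|V|+|V_q|\leq C$.
The H\"older continuity of $v_n$ gives
\begin{equation}\label{eq:crude}
V_q(x',\tilde q)-V_q(x',q)\geq c(\tilde q-q)^N\qquad\hbox{for}~-2\leq q\leq\tilde q\leq2,
\end{equation}
with $N=\max\{3,1/\beta\}$.
We have $V_{qq}=1/v_{nn}$, and $H:=-D^2_{x'}V$ is the Schur complement of $v_{nn}$ in $D^2v$.
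Therefore
\begin{equation}\label{eq:legendre}
H>0,\qquad\det H=g(x',V_q)\,V_{qq}.
\end{equation}
Note that $g(x',V_q(x',q))$ is nonincreasing in $q$.
Finally, we fix a universal $K$ such that
\[
\eta(x',q):=1+V(x',q)-Kq^2
\]
is negative on the boundary of $D=\{|x'|\leq L,\ |q|\leq1\}$.

\medskip\noindent\textbf{Step 2:} \textit{The three-point function.}
For $(x',q_3)\in D$ and $-2\leq q_1\leq q_2\leq q_3$, put $a=q_3-q_1$ and $b=q_3-q_2$.
A subscript $i$ on $V$, $H$, or $g$ denotes evaluation at $(x',q_i)$, and $V_i''=V_{qq}(x',q_i)$.
Define
\[
\Phi=bV_1-aV_2+(a-b)V_3,\qquad B=ab(a^k-b^k),\qquad\zeta=\kappa\,\eta_+(x',q_3)^N.
\]
We claim that, for a small universal $\kappa>0$,
\begin{equation}\label{eq:claim}
\Phi\geq\zeta B.
\end{equation}
First, by~\eqref{eq:crude},
\begin{equation}\label{eq:philower}
\Phi=b(a-b)\int_0^1\Big(V_q(x',q_2+tb)-V_q\big(x',q_2-t(a-b)\big)\Big)dt\geq c\,b(a-b)a^N,
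\end{equation}
while $0\leq B\leq k\,b(a-b)a^k$.
Suppose that $\Phi-\zeta B$ has a negative minimum.
At the minimum point we have $\eta>0$ and $0<b<a$, and~\eqref{eq:philower} yields
\begin{equation}\label{eq:asmall}
a\leq C\kappa^{1/N}\eta.
\end{equation}
For small $\kappa$ this gives $a<1$, so the point is interior.

\medskip\noindent\textbf{Step 3:} \textit{Second order conditions.}
Apart from the term containing $V_i$, the function $\Phi$ is affine in $q_i$.
Since $\partial_a^2B=k(k+1)a^{k-1}b$ and $\partial_b^2B=-k(k+1)ab^{k-1}$, the second derivatives in $q_1$ and $q_2$ give
\begin{equation}\label{eq:V12}
V_1''\geq k(k+1)\zeta a^{k-1},\qquad V_2''\leq k(k+1)\zeta b^{k-1}.
\end{equation}
Write $t=b/a\in(0,1)$.
As $\partial_{q_3}=\partial_a+\partial_b$, we find $|\partial_{q_3}B|\leq C(a-b)a^k$ and
\[
\partial_{q_3}^2B=(k+1)a^k\big(k(t-t^{k-1})+2(1-t^k)\big)\geq(k+1)(a-b)a^{k-1}.
\]
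The last inequality is clear if $k\geq2$.
If $k<2$, it follows from $t^{k-1}\leq t+(2-k)(1-t)$ and $k(2-k)\leq1$.
Moreover, $|\partial_{q_3}\zeta|\leq C\zeta/\eta$, and $\partial_{q_3}^2\zeta\geq-C\zeta/\eta$ because $V_{qq}\geq0$.
The condition $(a-b)V_3''\geq\partial_{q_3}^2(\zeta B)$ and~\eqref{eq:asmall} now give, for small $\kappa$,
\begin{equation}\label{eq:V3}
V_3''\geq\zeta a^{k-1}\big(k+1-Ca/\eta\big)\geq\zeta a^{k-1}.
\end{equation}
In the variables $x'$, we have $D^2_{x'}\zeta\geq-N(\zeta/\eta)H_3$ and $N\zeta B/\eta\leq C\kappa(a-b)$.
Hence $D^2_{x'}(\Phi-\zeta B)\geq0$ implies, for small $\kappa$,
\[
aH_2\geq bH_1+\tfrac12(a-b)H_3.
\]
By Minkowski's determinant inequality and~\eqref{eq:legendre},
\[
(g_2V_2'')^{\frac1{n-1}}\geq t\,(g_1V_1'')^{\frac1{n-1}}+\tfrac12(1-t)(g_3V_3'')^{\frac1{n-1}}.
\]
We insert~\eqref{eq:V12} and~\eqref{eq:V3}, and use $g_1\geq g_2$ and $g_3/g_2\geq\lambda/\Lambda$.
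With the notation~\eqref{eq:k}, the result is
\[
t^\theta\geq t+c_1(1-t).
\]
On the other hand, concavity gives $t^\theta\leq t+(1-\theta)(1-t)=t+\frac{c_1}2(1-t)$.
This contradiction proves~\eqref{eq:claim}.

\medskip\noindent\textbf{Step 4:} \textit{Conclusion.}
We have $V(0,q)\geq0=V(0,0)$, so $\eta(0,q)\geq1/2$ for $|q|\leq c$.
Apply~\eqref{eq:claim} at $x'=0$ to the points $0$, $q/2$, $q$, arranged in increasing order.
It gives $V(0,q)\geq c|q|^{k+1}$ for $|q|\leq c$.
For small $|y|$ and $q=v_n(0,y)$, we get
\[
qy=v(0,y)+V(0,q)\geq c|q|^{k+1}.
\]
Thus $|q|\leq C|y|^{1/k}$, and $v(0,y)\leq qy\leq C|y|^{1+1/k}$.
\end{proof}

The computation in the next proof is that of Collins and Tong~\cite{CT}.
We include it because our densities are discontinuous.

\begin{prop}[Almost homogeneity]\label{prop:mono}
Let $v\in\cE$ satisfy $\det D^2v=g=m_0+m_1\chi_K$.
Here $m_0,m_0+m_1\in[\lambda,\Lambda]$ are constants, $m_1\geq0$, and $K$ is a closed convex set containing $0$.
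For every $\vep>0$, the inequality
\begin{equation}\label{eq:good}
|x\cdot\nabla v-2v|\leq\vep\,4^{-j}\qquad\hbox{in}~S_{4^{-j}}
\end{equation}
fails for at most $C(n,\lambda,\Lambda,\vep)$ integers $j$.
Consequently, for every $\sigma<1$, we have $v(x)\leq C(n,\lambda,\Lambda,\sigma)|x|^{1+\sigma}$ in $B_{c_0}$.
\end{prop}

\begin{proof}
Set $\Psi=x\cdot\nabla v$, $\phi=\Psi-2v$, and
\[
I(h)=h^{-\frac n2-1}\int(h-\Psi)_+\,g\,dx.
\]
Since $\Psi\geq v$, we have $0\leq I(h)\leq\Lambda h^{-n/2}|S_h|\leq C$.

Suppose first that $v$ and $g$ are smooth, with $x\cdot\nabla g\leq0$.
Then
\[
v^{ij}\Psi_{ij}=2n+x\cdot\nabla\log g\leq2n,\qquad v^{ij}\Psi_i\Psi_j=4\Psi+v^{ij}\phi_i\phi_j,
\]
where the second identity follows from $\nabla\Psi=D^2v\,x+\nabla v$ and $\nabla\phi=D^2v\,x-\nabla v$.
The matrix $gv^{ij}$ is divergence free.
Multiplying the first relation by $(h-\Psi)_+g$ and integrating by parts, we obtain
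\[
\int_{\{\Psi<h\}}\big(4\Psi+v^{ij}\phi_i\phi_j\big)g\leq2n\int(h-\Psi)_+g.
\]
Therefore, for almost every $h$,
\[
h^{\frac n2+2}I'(h)=\int_{\{\Psi<h\}}\Psi g-\frac n2\int(h-\Psi)_+g\leq-\frac14\int_{\{\Psi<h\}}v^{ij}\phi_i\phi_j\,g.
\]
By~\eqref{eq:class}, $\Psi<C_1$ in $S_1$ for a universal $C_1$, and $\int_{S_1}\Delta v\leq C$.
Also $|\nabla\phi|^2\leq\Delta v\;v^{ij}\phi_i\phi_j$.
The Cauchy--Schwarz and Poincar\'e inequalities then give
\begin{equation}\label{eq:deficit}
I(C_1)-I(4C_1)\geq c\Big(\inf_{t\in\R}\int_{S_1}|\phi-t|\Big)^2.
\end{equation}

By Remark~\ref{rem:approx}, \eqref{eq:deficit} extends to $g=m_0+m_1\chi_K$, once we approximate $\chi_K$ by smooth, radially nonincreasing functions.
For this, let $d_i$ be the mollification of the convex function $\dist(\cdot,K)$ at scale $i^{-2}$.
Let $\xi$ be smooth and nonincreasing, with $\xi=1$ on $(-\infty,1]$ and $\xi=0$ on $[2,\infty)$.
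Then $\xi(id_i)\to\chi_K$, and $x\cdot\nabla d_i\geq d_i(x)-d_i(0)\geq0$ wherever $id_i\geq1$.

The function $\phi$ vanishes at $0$ and has a universal H\"older norm in $S_1$.
Hence the right-hand side of~\eqref{eq:deficit} is at least $c(\vep)>0$ if $\sup_{S_1}|\phi|>\vep$.
The rescaling $v\mapsto h^{-1}v(A_{0,h}\,\cdot\,)$ preserves the hypotheses and replaces $I$ by $I(h\,\cdot\,)$.
So the sequence $I(4^{-j}C_1)$ is nondecreasing in $j$, and it increases by at least $c(\vep)$ at each $j$ for which~\eqref{eq:good} fails.
As $I$ is bounded, the first claim follows.

For the second claim, fix a unit vector $e$ and define $\rho_j>0$ by $v(\rho_je)=4^{-j}$.
The derivative of $\log v(te)$ with respect to $\log t$ is $\Psi/v\geq1$.
If~\eqref{eq:good} holds, it is at least $2-4\vep$ on $(\rho_{j+1},\rho_j)$.
Thus $\rho_{j+1}\geq\rho_j/4$ for all $j$, and $\rho_{j+1}\geq4^{-1/(2-4\vep)}\rho_j$ for all but boundedly many $j$.
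Since $\rho_0\geq c_0$, it remains to choose $2-4\vep=1+\sigma$.
\end{proof}

We can now identify the blow-ups of the flat problem.
The use of second differences together with Theorem~\ref{thm:CG} follows Caffarelli and Li~\cite{CL}.

\begin{cor}\label{cor:flat}
Let $v\in\cE$, and suppose that $\det D^2v=f_0$ is constant in each half-space $\{\pm x_n>0\}$.
Then every blow-up $P$ of $v$ at $0$ belongs to $\cP_M$, for a universal $M$, and $\det D^2P=f_0$.
\end{cor}

\begin{proof}
Our rescalings preserve the two half-spaces, so $\det D^2P=f_0$.
Proposition~\ref{prop:mono}, with $K$ the denser half-space, gives $\sup_{S_h}|x\cdot\nabla v-2v|=o(h)$ as $h\to0$.
Hence $P$ is homogeneous of degree two.

Fix a unit vector $e\perp e_n$.
We approximate $P$ as in Remark~\ref{rem:approx}, with densities depending only on $x_n$.
Theorem~\ref{thm:pog} gives $P_{ee}\leq C$ near $0$, and so everywhere by homogeneity.
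Thus
\[
W(x)=P(x+e)+P(x-e)-2P(x)\geq0
\]
has a finite supremum $m$.
If $\tilde P$ is one of the smooth approximations, then $\tilde P^{ij}(x)\tilde P_{ij}(x\pm e)\geq n$ by the arithmetic-geometric mean inequality.
Its second difference $\tilde W$ therefore satisfies $\tilde P^{ij}\tilde W_{ij}\geq0$.
We apply Theorem~\ref{thm:CG} to $m+o(1)-\tilde W$ and pass to the limit.
For the sections of $P$ and each $t>0$, this gives
\[
\frac{|\{m-W>t\}\cap S_h|}{|S_h|}\leq C\Big(t^{-1}\inf_{S_h}(m-W)\Big)^{\beta_0}\longrightarrow0\qquad\hbox{as}~h\to\infty.
\]
By homogeneity, the bounded functions $W(x/s)=s^{-2}\big(P(x+se)+P(x-se)-2P(x)\big)$ converge to $m$ in measure on $S_1$ as $s\to0$.
Hence $P_{ee}\equiv m$.

As $e$ is arbitrary, $P=\frac12Hx'\cdot x'+b(x_n)\cdot x'+c(x_n)$ for a constant matrix $H$.
The function $b$ is $C^1$ and positively homogeneous of degree one, so it is linear.
The function $c$ is positively homogeneous of degree two.
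Thus $P\in\cP$.
Finally, $0\leq P\leq C$ in $B_1$ bounds $D^2P$ from above, and $\det D^2P\geq\lambda$ bounds it from below.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We begin with the pointwise estimate.
The iteration is modeled on~\cite[Theorem~5.1]{ES}.

\begin{proof}[Proof of Theorem~\ref{thm:pointwise}]
We use Lemmas~\ref{keylemma} and~\ref{lem:improve} with $2M$ in place of $M$.
Let $C_1\geq1$ be the constant in the first, let $\rho$ be the radius in the second, and put $L=2C_1\rho^{-2-\mu}$.
Define
\[
d_0=L\vep_0,\qquad d_j=\max\big\{L\omega(\rho^j),\ \rho^\mu d_{j-1}\big\}\quad\hbox{for}~j\geq1.
\]
Then $d_j\leq L\vep_0\rho^{\mu j}+L\sum_{i=1}^j\rho^{\mu(j-i)}\omega(\rho^i)$.
Since $\omega(\rho^i)\leq C\int_{\rho^i}^{\rho^{i-1}}\omega(t)\frac{dt}t$, it follows that
\begin{equation}\label{eq:sum}
\sum_{i\geq j}d_i\leq C\varpi(\rho^j)\leq2C\vep_0.
\end{equation}
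Starting from $P_0=P$, we construct $P_j\in\cP_{2M}$ with $\det D^2P_j=\det D^2P$ and
\begin{equation}\label{eq:induction}
\sup_{B_{\rho^j}}|u-P_j|\leq d_j\rho^{2j},\qquad\sup_{B_{\rho^j}}|P_{j+1}-P_j|\leq Cd_j\rho^{2j}.
\end{equation}

Given $P_j$, let $\hat u=\rho^{-2j}u(\rho^j\,\cdot\,)$ and $\hat P=\rho^{-2j}P_j(\rho^j\,\cdot\,)$.
By~\eqref{eq:flatness}, Lemma~\ref{keylemma} applies to $\hat u$ with $\delta=\omega(\rho^j)$.
It provides a solution $v$ of the flat problem in $B_{3/4}$ with
\[
|\hat u-v|\leq C_1\omega(\rho^j)\leq\tfrac12\rho^{2+\mu}d_j.
\]
In particular $|v-\hat P|\leq2d_j$, and $2d_j\leq\vep_1$ if $\vep_0$ is small.
Lemma~\ref{lem:improve} gives $P'$ such that
\[
\sup_{B_\rho}|\hat u-P'|\leq\rho^{2+\mu}d_j\leq\rho^2d_{j+1}.
\]
Scaling $P'$ back defines $P_{j+1}$ and proves~\eqref{eq:induction}.

By~\eqref{eq:induction}, the coefficients of degree $l\in\{0,1,2\}$ of $P_{j+1}-P_j$ are at most $Cd_j\rho^{(2-l)j}$.
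In view of~\eqref{eq:sum}, the functions $P_j$ remain in $\cP_{2M}$ if $\vep_0$ is small, and they converge to some $P_*\in\cP_{2M}$.
Moreover,
\[
\sup_{B_{\rho^j}}|u-P_*|\leq C\rho^{2j}\sum_{i\geq j}d_i\leq C\rho^{2j}\varpi(\rho^j).
\]
The estimate for all $r\leq1$ follows, because $\varpi$ is nondecreasing and $\varpi(r/\rho)\leq\rho^{-\mu}\varpi(r)$.
\end{proof}

The next result reduces the regularity question to a growth bound at a single point.

\begin{prop}\label{prop:criterion}
Let $u$ solve~\eqref{eq:main}, with $\Gamma\in C^{1,\alpha}$ for some $\alpha\in(0,1]$ and $f^\pm$ Dini continuous.
Let $x_0\in\Gamma$, and suppose that $u-\ell_{x_0}\leq C|x-x_0|^{1+\sigma}$ near $x_0$, where
\begin{equation}\label{eq:condition}
(1+\alpha)\Big(1-\frac n2(1-\sigma)\Big)>1.
\end{equation}
Then $u$ is $C^{1,1}$ near $x_0$.
If $f^\pm\in C^{0,\gamma}$ with $\gamma\leq\alpha$ and $\gamma<1$, then $u$ is $C^{2,\gamma}$ in $\opm\cup\Gamma$ near $x_0$.
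\end{prop}

\begin{proof}
We may assume that $x_0=0$ and $\ell_0=0$.
We may also assume that $\opm=\{\pm F>0\}$ near $0$, where $F\in C^{1,\alpha}$ and $\nabla F(0)=e_n$.

\medskip\noindent\textbf{Step 1:} \textit{The interface flattens.}
Let $A_h=A_{0,h}$.
The section $S_h$ contains a ball of radius $ch^{1/(1+\sigma)}$ centered at $0$.
By~\eqref{eq:john},
\[
\|A_h^{-1}\|\leq Ch^{-\frac1{1+\sigma}},\qquad\|A_h\|\leq\det A_h\,\|A_h^{-1}\|^{n-1}\leq Ch^{\frac n2-\frac{n-1}{1+\sigma}}.
\]
Thus~\eqref{eq:condition} implies
\begin{equation}\label{eq:flatten}
\|A_h\|^{1+\alpha}\|A_h^{-1}\|\to0\qquad\hbox{as}~h\to0.
\end{equation}
If $A^Te_n$ is a positive multiple of $e_n$, the function $F_A=F(A\,\cdot\,)/|A^Te_n|$ satisfies
\[
\nabla F_A(0)=e_n,\qquad[\nabla F_A]_{C^{0,\alpha}}\leq C\|A\|^{1+\alpha}\|A^{-1}\|.
\]
By~\eqref{eq:flatten}, $F_{A_h}\to x_n$ locally uniformly.
Hence any blow-up $v=\lim h_j^{-1}u(A_{h_j}\,\cdot\,)$ has density $f^\pm(0)$ in $\{\pm x_n>0\}$.

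\medskip\noindent\textbf{Step 2:} \textit{Reaching the perturbative regime.}
By Corollary~\ref{cor:flat}, some rescalings $\tilde h_i^{-1}v(\tilde A_i\,\cdot\,)$ converge to a function $P\in\cP_M$ with the same density as $v$.
Given $\vep>0$, we fix $i$ large and then $j$ large.
Set $A=A_{h_j}\tilde A_i$ and $\tilde u=(h_j\tilde h_i)^{-1}u(A\,\cdot\,)$.
Then $\det D^2\tilde u=f(A\,\cdot\,)$, the new interface is $\tilde\Gamma=\{F_A=0\}$, and
\[
\|\tilde u-P\|_{L^\infty(B_2)}\leq\vep,\qquad[\nabla F_A]_{C^{0,\alpha}(B_2)}\leq\vep,\qquad\|A\|\leq\vep.
\]

Let $\omega_f$ be a Dini modulus for $f^\pm$ near $0$, and let $z\in\tilde\Gamma\cap B_\vep$.
We translate $z$ to the origin and rotate by an angle $O(\vep)$, so that the normal to $\tilde\Gamma$ at $z$ becomes $e_n$.
We also add to $P$ multiples of $(x_n)_\pm^2$ of size $O(\omega_f(\vep))$, so that its densities become $f^\pm(Az)$.
In these coordinates $|\tilde u-P|\leq C(\vep+\omega_f(\vep))$ in $B_1$, and~\eqref{eq:flatness} holds with
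\[
\omega(r)=2\vep r^\alpha+\omega_f(\vep r).
\]
For small $\vep$, Theorem~\ref{thm:pointwise} therefore applies at every $z\in\tilde\Gamma\cap B_\vep$, with $2M$ in place of $M$ and with the same function $\varpi$.
If $f^\pm\in C^{0,\gamma}$, we take $\mu\in(\gamma,1)$, and then $\varpi(r)\leq Cr^\gamma$.
Lemma~\ref{lem:patch} gives the conclusion for $\tilde u$, and hence for $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Take $\sigma\in(1/n,1/k)$, with $k$ as in Proposition~\ref{prop:three}.
Since $\Gamma$ is Lipschitz, each point of $\Omega$ is the center of a ball $B\subset\Omega$ in which $\chi_{\Omega^+}$ is nondecreasing along $n$ linearly independent unit vectors.
Let $e$ be one of them, and let $F\subset B$ be compact.

Consider a blow-up $v$ along $F$, with $A_j^{-1}e/|A_j^{-1}e|\to e'$.
Passing to a subsequence, $x_j\to\bar x$.
If $\bar x\notin\Gamma$, then $\det D^2v$ is constant.
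If $\bar x\in\Gamma$, then
\[
\det D^2v=f^-(\bar x)+\big(f^+(\bar x)-f^-(\bar x)\big)\chi,
\]
where $\chi$ is a weak-$*$ limit of $\chi_{\Omega^+}(x_j+A_j\,\cdot\,)$, and so $\partial_{e'}\chi\geq0$.
In both cases $\det D^2v$ is monotone along $e'$.

Proposition~\ref{prop:three} and Lemma~\ref{lem:growth} give $(u-\ell_x)(x+te)\leq C|t|^{1+\sigma}$ for $x\in F$ and small $|t|$.
This holds for $n$ independent directions.
By convexity, $0\leq(u-\ell_x)(y)\leq C|y-x|^{1+\sigma}$ for $x\in F$ and $|y-x|\leq1/C$.
Hence $u\in C^{1,\sigma}_{\rm loc}(B)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Away from $\Gamma$ the result is known~\cite{C3,JW}.
For $n=2$ and $\alpha=1$, condition~\eqref{eq:condition} reads $\sigma>1/2$.
By Theorem~\ref{thm:holder}, Proposition~\ref{prop:criterion} applies at every point of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
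Again it suffices to consider $x_0\in\Gamma$.
Let $B$ be as in the statement, and let $v$ be a blow-up at $x_0$.
The closed convex sets $A_j^{-1}\big(\overline{\Omega^+\cap B}-x_0\big)$ contain the origin.
Along a subsequence they converge locally to a closed convex set $K\ni0$, and their characteristic functions converge almost everywhere.
Thus
\[
\det D^2v=f^-(x_0)+\big(f^+(x_0)-f^-(x_0)\big)\chi_K.
\]
By Proposition~\ref{prop:mono}, Lemma~\ref{lem:growth}, and convexity, $u-\ell_{x_0}\leq C_\sigma|x-x_0|^{1+\sigma}$ near $x_0$, for every $\sigma<1$.
Condition~\eqref{eq:condition} holds when $\sigma$ is close to $1$, and we conclude by Proposition~\ref{prop:criterion}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ot}]
By~\cite{C5}, the optimal map is the gradient of a strictly convex function $u\in C^{1,\beta}_{\rm loc}(X)$, which is an Alexandrov solution of $\det D^2u=\rho_0/\rho_1(\nabla u)$.
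The right-hand side is H\"older continuous on each side of $\Gamma$, and its jump has the same sign as that of $\rho_0$.
Theorem~\ref{thm:plane} or Theorem~\ref{thm:convex}, applied in balls, gives $u\in C^{1,1}_{\rm loc}(X)$.
The equation then bounds $D^2u$ from below.
The right-hand side is now piecewise $C^{0,\alpha}$, and a second application of the same theorem completes the proof.
\end{proof}

\begin{rem}
The counterexamples require a jump of definite size.
If $f^+(x_0)/f^-(x_0)$ is close enough to $1$, depending on $n$ and $\alpha$, the $W^{2,p}$ estimates of~\cite{C3} give an exponent $\sigma$ satisfying~\eqref{eq:condition}.
Proposition~\ref{prop:criterion} then applies to any $C^{1,\alpha}$ interface, in any dimension.
\end{rem}

\appendix

\section{Regularity up to the interface}\label{sec:patch}

We record how expansions at the points of $\Gamma$ combine with interior estimates; compare~\cite[Appendix~A]{ES}.

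\begin{lem}\label{lem:patch}
Let $u$ solve~\eqref{eq:main} near $0\in\Gamma$, with $\Gamma\in C^1$ and $f^\pm$ Dini continuous.
Suppose that for each $z\in\Gamma$ near $0$ there is a function $P_z$ with
\[
\sup_{B_r(z)}|u-P_z|\leq Cr^2\varpi(r)\qquad\hbox{for}~r\leq r_0,
\]
where $\varpi(r)\to0$ as $r\to0$.
Assume that $P_z$ belongs to $\cP_M$ and has densities $f^\pm(z)$, in orthonormal coordinates centered at $z$ with $e_n=\nu(z)$.
Here $C$, $r_0$, $M$, and $\varpi$ do not depend on $z$.

Then $u$ is $C^{1,1}$ near $0$.
If $f^\pm\in C^{0,\gamma}$ and $\varpi(r)\leq Cr^\gamma$ for some $\gamma\in(0,1)$, then $u$ is $C^{2,\gamma}$ in $\opm\cup\Gamma$ near $0$.
\end{lem}

\begin{proof}
Let $x\in\Omega^+$ be close to $0$, and let $z\in\Gamma$ realize $d=\dist(x,\Gamma)$.
The ball $B_d(x)$ lies on one side of the tangent plane at $z$, so $P_z$ is a polynomial there.
In $B_1$, set
\[
\hat u=d^{-2}u(x+d\,\cdot\,),\qquad\hat P=d^{-2}P_z(x+d\,\cdot\,).
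\]
Then $|\hat u-\hat P|\leq C\varpi(2d)$, which is small.
Hence a section of $\hat u$ at $0$, of fixed height, lies between $B_c$ and $B_{1/2}$.
The interior estimate for Dini densities~\cite{JW} gives $|D^2u(x)|=|D^2\hat u(0)|\leq C$.
The same argument applies in $\Omega^-$.
As $u\in C^1$, it is $C^{1,1}$ near $0$.

In the H\"older case, \cite{C3} bounds $D^2\hat u$ in $C^{0,\gamma}(B_{c/2})$.
So $w=\hat u-\hat P$ solves
\[
a^{ij}w_{ij}=f^+(x+d\,\cdot\,)-f^+(z),\qquad(a^{ij})=\int_0^1\cof\big(D^2\hat P+tD^2w\big)\,dt,
\]
with coefficients that are uniformly elliptic and bounded in $C^{0,\gamma}(B_{c/2})$.
The $C^{0,\gamma}$ norm of the right-hand side and the supremum of $|w|$ are at most $Cd^\gamma$.
Schauder estimates give $[D^2w]_{C^{0,\gamma}(B_{c/4})}\leq Cd^\gamma$, that is,
\[
[D^2u]_{C^{0,\gamma}(B_{cd/4}(x))}\leq C.
\]
Two points of $\Omega^+$ near $0$, at distance $s$ from each other, can be joined by a chain of such balls, with radii at most $Cs$ and boundedly many balls of each dyadic size.
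Summing along the chain, the Hessians at the two points differ by at most $Cs^\gamma$.
The same holds in $\Omega^-$.
\end{proof}

\end{document}
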